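\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cond}[thm]{Condition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T^3}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{Sound Waves in an Interacting Bose Gas Beyond Mean-Field Theory:\\ the Euler Equations to All Orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study bosons on a three-dimensional torus of side $L$, at a density of order $\rho$, with a smooth repulsive pair potential $\rho^{-1}U$ of positive type. We keep $\rho$ fixed, let $L\to\infty$, and follow the Schr\"odinger evolution of a local ground state for times of order $L$. We prove that the density and the current obey the compressible Euler equations with the pressure of the exact many-body ground state, up to an error smaller than every power of $\rho^{-1}$. The flow must be smooth, but it may have large amplitude and vorticity. No ergodicity or other property of the many-body dynamics is assumed. In particular, the speed of sound is given by the ground-state compressibility to all orders in $\rho^{-1}$. Its first correction to Bogolyubov's value is of Lee--Huang--Yang type.
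\end{abstract}

\tableofcontents

\section{Introduction}

At zero temperature, the large-scale motion of a Bose fluid is expected to depend on its microscopic structure through a single function, the ground-state energy per volume $e(r)$ at density $r$. In Landau's theory \cite{Lan} the fluid obeys the Euler equations with pressure $re'(r)-e(r)$, and sound travels with speed $\sqrt{re''(r)}$. Bogolyubov \cite{Bog} found this speed microscopically at leading order and Beliaev \cite{Bel} at the next order. Gavoret and Nozi\`eres \cite{GN} obtained it by a formal analysis of all orders of perturbation theory. The same principle underlies the prediction \cite{PS} that the Lee--Huang--Yang energy \cite{LHY} shifts the oscillation frequencies of cold gases. Our aim is to derive it from the Schr\"odinger equation.

We consider $N$ bosons on the torus $\Lambda=\R^3/L\mathbb Z^3$ with Hamiltonian
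\begin{equation}\label{H}
H=-\frac12\sum_{i=1}^N\Delta_{x_i}+V,\qquad V=\frac1\rho\sum_{i<i'}U(x_i-x_{i'}).
\end{equation}
Planck's constant and the mass equal one, $U$ is periodized, and $N/L^3$ is of order $\rho$. Mean-field theory corresponds to $\rho=\infty$, and quantum corrections come with powers of $\rho^{-1}$.

Deckert, Fr\"ohlich, Pickl and Pizzo \cite{DFPP} derived a Hartree equation for localized sound waves in this scaling, and from it Bogolyubov's speed of sound. Their volume has to be small compared with $\rho$. They singled out the problem of taking the thermodynamic limit first, at fixed $\rho$. Petrat, Pickl and Soffer \cite{PPS} improved the estimates and justified Bogolyubov's dynamics, still for restricted volumes; see also \cite{LPS}. Ferretti and Koskinen \cite{FK,Fer} treat the iterated limit $L\to\infty$, $\rho\to\infty$ at the Hartree level, for times that do not grow with $L$. Expansions of the dynamics to all orders are known when the gas occupies a fixed volume \cite{BPPS}. For the ground-state energy in the thermodynamic limit, Bogolyubov's correction was established at high density by Giuliani and Seiringer \cite{GS}; for the dilute gas see \cite{YY,FS}.

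The compressible Euler equations have been derived from bosonic dynamics by Chen, Shen, Wu and Zhang \cite{CSWZ} and by Chong, Shen and Zhang \cite{CSZ}, in joint limits in which only the leading term of the pressure survives. Nachtergaele and Yau \cite{NY}, following \cite{OVY}, obtained the exact pressure for fermions at positive temperature. Their theorem is conditional on an ergodic hypothesis and on two bounds for the evolved state.

In this paper we take $L\to\infty$ at fixed $\rho$, for waves of macroscopic length and for times of order $L$. We show that Landau's description, with the exact ground-state energy of \eqref{H}, is then correct up to an error $O(\rho^{-\gamma})$ for every $\gamma$. To our knowledge, not even the first correction to the speed of sound had been derived from three-dimensional many-body dynamics in this limit.

The outer layer of the proof is the relative energy method \cite{Daf,Bre}. It requires the deviation of the stress from the ground-state pressure to be bounded \emph{linearly} by the excess energy. The variational principle gives only a square root, so one has to gain from averaging in time. This is usually the role of ergodicity. We replace it by an explicit construction in three steps.

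First we factorize $H$ to arbitrary order, using a wave function whose logarithm is a polynomial in the density. This ansatz goes back to Bogolyubov and Zubarev \cite{BZ}; see also \cite{Fee}. Next we saturate the polynomials where the density fluctuations are large, and show that the excess energy pays for these regions. Finally we write the troublesome part of the stress as a second time derivative, in the spirit of the correctors of homogenization theory. The last step loses one logarithm, which can be tolerated as in Yudovich's argument \cite{Yud}. Bose--Einstein condensation is never used.

\paragraph{Outline:} Section~\ref{sec:not} fixes the notation, Section~\ref{sec:res} states the results, and Section~\ref{sec:proofs} contains the proofs. Some elementary facts are verified in the Appendix.

\subsection{Notation}\label{sec:not}
\begin{enumerate}
\item We set $h=1/\rho$, $\T=\R^3/\mathbb Z^3$ and $\widehat U(k)=\int e^{-ikx}U(x)\,dx$. Functions and measures on $\Lambda$ are regarded as periodic on $\R^3$.
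\item A Fourier multiplier and the corresponding operator are denoted by the same letter. For a multiplier, $\|\cdot\|_1$ is the total variation of its convolution kernel on $\R^3$.
\item $I\subset(0,\infty)$ is a compact interval of densities. Unless indicated otherwise, $C$ and $c$ are positive constants that depend only on $U$ and $I$.
\item In the proofs an integer $M$ fixes the accuracy, and $\rho$ is large depending on $U,I,M$. We write $x\lesssim y$ for $x\le(\log\rho)^{C_M}y$. It is important that $C$ and $c$ do \emph{not} depend on $M$.
\end{enumerate}

\subsection{Main Results}\label{sec:res}

Throughout the paper,
\[
U\in C_c^\infty(\R^3)\ \text{ is radial},\qquad U\ge0,\qquad \widehat U\ge0,\qquad U\not\equiv0 .
\]
Let $E(N,L)$ be the lowest eigenvalue of $H$. The limit
\[
e_\rho(r)=\lim_{L\to\infty,\ N/L^3\to\rho r}\ \frac{E(N,L)}{\rho L^3}
\]
exists, is convex in $r$, and is the same for Dirichlet boundary conditions \cite{Rue,Rob}. The constant trial function gives $0\le e_\rho(r)\le\frac12\widehat U(0)r^2$. Bogolyubov's dispersion law and zero-point energy are
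\[
\omega(k)=\sqrt{r\widehat U(k)k^2+\tfrac14k^4},\qquad
e_{\rm B}(r)=\frac12\int\Big(\omega(k)-\frac{k^2}2-r\widehat U(k)\Big)\frac{dk}{(2\pi)^3}.
\]
To write down the Euler equations one has to differentiate $e_\rho$. Our first result allows this at the accuracy we need.

\begin{thm}\label{thm:eos}
There are functions $\bar e_\rho\in C^\infty(0,\infty)$ such that, for every $I$, every $\gamma\in\mathbb N$ and all sufficiently large $\rho$,
\[
\sup_I|\bar e_\rho-e_\rho|\le\rho^{-\gamma},\qquad
\big\|\bar e_\rho-\tfrac12\widehat U(0)r^2-\rho^{-1}e_{\rm B}\big\|_{C^\gamma(I)}\le\rho^{-2}(\log\rho)^{C_\gamma}.
\]
\end{thm}

By interpolation, two such families agree, with all their derivatives, to all orders in $\rho^{-1}$. We fix one and define the pressure $p_\rho(r)=r\bar e_\rho'(r)-\bar e_\rho(r)$. The Euler equations are
\begin{equation}\label{euler}
\partial_tr+\dv(ru)=0,\qquad \partial_tu+u\cdot\nabla u+r^{-1}\nabla p_\rho(r)=0 .
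\end{equation}

\begin{cond}\label{cond}
The pair $(r_t,u_t)$ is a smooth solution of \eqref{euler} on $[0,T]\times\T$, with $r$ taking values in $I$ and
\[
\sup_t\|u_t\|_\infty+\int_0^T\|\nabla u_t\|_\infty\,dt\le\Gamma .
\]
The solution and $T<\infty$ may depend on $\rho$. For each $L$, $\Psi_0\in H^1(\Lambda^N)$ is a normalized symmetric wave function, and $N=O(L^3)$.
\end{cond}

Let $\Psi_t=e^{-itH}\Psi_0$. The macroscopic density and current are the measures on $\T$ defined by
\begin{align*}
\int\phi\,dn^L_t&=\frac1{\rho L^3}\sum_i\big\langle\Psi_{Lt},\phi(x_i/L)\Psi_{Lt}\big\rangle,\\
\int\phi\,dJ^L_t&=\frac1{\rho L^3}\sum_i\Im\big\langle\Psi_{Lt},\phi(x_i/L)\nabla_{x_i}\Psi_{Lt}\big\rangle .
\end{align*}
The only requirement on the initial state will be that its excess energy
\[
\mathcal E_L=\frac{\langle\Psi_0,H\Psi_0\rangle}{\rho L^3}-\int u_0\cdot dJ_0^L+\int\Big(\frac{|u_0|^2}2-\bar e_\rho'(r_0)\Big)dn_0^L+\int p_\rho(r_0)\,dx
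\]
is small. We call the states $\Psi_0$ \emph{local ground states} if, as $L\to\infty$,
\[
n_0^L\rightharpoonup r_0,\qquad J_0^L\rightharpoonup r_0u_0,\qquad
\frac{\langle\Psi_0,H\Psi_0\rangle}{\rho L^3}\to\int\Big(\frac12r_0|u_0|^2+e_\rho(r_0)\Big)dx .
\]
They exist for all profiles $(r_0,u_0)$; see the Appendix. For them $\mathcal E_L\to\int(e_\rho-\bar e_\rho)(r_0)$, which is smaller than every power of $\rho^{-1}$. If $u_0=0$, the variational principle gives the same upper bound for the ground state, with the same $N$, in the external potential $-\bar e_\rho'(r_0(x/L))$. Switching off a potential is also how sound is excited experimentally \cite{And}.

Our main result is the following.

\begin{thm}\label{thm:euler}
For every $\gamma\in\mathbb N$ there are $\gamma'$ and $\rho_0$, depending only on $U,I,\Gamma,\gamma$, with the following property. Let $\rho\ge\rho_0$, assume Condition~\ref{cond}, and suppose that $\limsup_{L\to\infty}\mathcal E_L\le\rho^{-\gamma'}$. Then, for all $\phi\in C(\T)$ with $|\phi|\le1$,
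\[
\limsup_{L\to\infty}\ \sup_{0\le t\le T}\ \bigg(\Big|\int\phi\,(dn_t^L-r_t\,dx)\Big|+\Big|\int\phi\,(dJ_t^L-r_tu_t\,dx)\Big|\bigg)\le\rho^{-\gamma}.
\]
\end{thm}

The constants do not depend on $T$. Waves of small amplitude can therefore be followed for many periods.

\begin{thm}\label{thm:sound}
Let $f\in C^\infty(\T)$ and $v_{\rm s}=\sqrt{\bar e_\rho''(1)}$. There are $c,C>0$, depending on $U$ and $f$, such that the following holds for every $\gamma$ and all sufficiently large $\rho$. If $0<\alpha\le c$ and the $\Psi_0$ are local ground states for $r_0=1+\alpha f$, $u_0=0$, then
\[
\limsup_{L\to\infty}\Big|\int\phi\,dn_t^L-\int\phi\,\Big(1+\alpha\cos\big(v_{\rm s}t\sqrt{-\Delta}\big)f\Big)dx\Big|\le C\alpha^2t+\rho^{-\gamma}
\]
for $0\le t\le c/\alpha$ and all $\phi\in C(\T)$ with $|\phi|\le1$. Moreover, with $\omega$ taken at $r=1$,
\begin{equation}\label{speed}
v_{\rm s}^2=\widehat U(0)-\frac1{8\rho}\int\frac{k^4\widehat U(k)^2}{\omega(k)^3}\frac{dk}{(2\pi)^3}+O\big(\rho^{-2}(\log\rho)^C\big).
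\end{equation}
\end{thm}

Since $\alpha$ may be any negative power of $\rho$, this identifies the speed of propagation with the thermodynamic speed $v_{\rm s}$ to all orders. The first term in \eqref{speed} is Bogolyubov's. The second changes the phase of the wave by an amount of order one at $t\sim\rho$.

For a weak potential of fixed shape, the second term equals
\[
-\frac1\rho\int\frac{\widehat U(k)^2}{k^2}\frac{dk}{(2\pi)^3}+\frac{2}{\pi^2\rho}\,\widehat U(0)^{5/2}\,(1+o(1)).
\]
Here the integral is the second Born term of $4\pi\rho\mathfrak a$, where $\mathfrak a$ is the scattering length of $U/\rho$. The remaining term is the relative correction $8\sqrt{\rho\mathfrak a^3/\pi}$ to the speed of sound predicted in \cite{LHY,Bel}.

\begin{rem}
We do not prove that the error vanishes at fixed $\rho$; effects smaller than all powers of $\rho^{-1}$ are not resolved. Nor do we treat shocks, or the excitations of microscopic size considered in \cite{DFPP}. Some assumption like $\widehat U\ge0$ is needed, since $\omega^2$ can otherwise be negative.
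\end{rem}

\section{Proofs}\label{sec:proofs}

The argument is arranged as follows.
\begin{itemize}
\item Section~\ref{sec:key} constructs an approximate ground state. Its main result, Lemma~\ref{lem:key}, bounds the deviation from this state by the excess energy, uniformly in the volume.
\item Section~\ref{sec:main} proves Theorems~\ref{thm:eos} and~\ref{thm:euler} from Lemma~\ref{lem:key} and two further estimates.
\item Sections~\ref{sec:stress} and~\ref{sec:upper} supply these estimates, one for the averaged stress and one for the ground-state energy.
\item Section~\ref{sec:sound} proves Theorem~\ref{thm:sound}.
\end{itemize}

\subsection{Controlling the deviation from the ground state}\label{sec:key}

Fix a constant $r\in I$ and an integer $M\ge8$, and set
\[
\eta=h^M,\qquad\lambda=\log(1/\eta).
\]
The number $\eta$ serves both as an infrared cutoff and as the target accuracy.

\subsubsection{Averages}

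For a configuration $X=(x_1,\dots,x_N)$ put
\[
n=h\sum_i\delta_{x_i},\qquad\nu=n-r,\qquad g=\kappa\nu,\qquad\kappa=(1-\Delta)^{-3}.
\]
The kernel of $\kappa$ is $(1+|x|)e^{-|x|}/32\pi$. It is a $C^2$ probability density, it dominates its gradient, and its derivatives of order at most five are integrable. Commuting $\kappa^{-1}$ with a smooth function $f$ therefore gives
\begin{equation}\label{leib}
|\kappa(f\nu)|\le C\|f\|_{C^6}\ \mu*|g|
\end{equation}
for a fixed probability measure $\mu$.

Consider any sequence $L\to\infty$ of normalized solutions $\Psi_t$ with $N+\langle H\rangle=O(L^3)$. Let $0\le\theta\in C_c^\infty(\R\times\T)$ with $\int\theta=1$. A \emph{field} is a function or measure $F$ on $\Lambda$ that depends on $X$ and $t$. We write
\[
\E F=L^{-3}\int dt\int dX\,|\Psi_{Lt}(X)|^2\int_\Lambda\theta(t,x/L)\,F(dx),\qquad\|F\|^2=\E|F|^2 .
\]
Let $\xi_i=\nabla_{x_i}\Psi/\Psi$, with $\xi_i=0$ where $\Psi=0$, and let $nf(\xi)$ stand for $h\sum_if(\xi_i)\delta_{x_i}$. The current is $n\Im\xi$. The energy density and the stress are
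\[
\mathcal H=\tfrac12n|\xi|^2+\tfrac12n\,U*n-\tfrac h2U(0)n,\qquad
\Pi=n\Re(\bar\xi\otimes\xi)+\tfrac12n\,W*n,
\]
where $W(x)=-x\otimes\nabla U(x)$. Since $U\ge0$ and $U(0)>0$, we have $\int_\Lambda(\kappa n)^2\le C\int_\Lambda n\,U*n$. Hence $\E g^2$, $\E n|\xi|^2$ and $\E|\Pi|$ stay bounded as $L\to\infty$.

\emph{All relations involving $\E$ are meant up to terms that vanish as $L\to\infty$ at fixed $\rho$.} With this convention we have the following rules, which are proved in the Appendix.
\begin{enumerate}
\item $\E(\mu*F)=\mu(\R^3)\,\E F$ for every finite measure $\mu$.
\item Multipliers with $\|\cdot\|_1<\infty$ behave as on $\R^3$. They can be moved from one factor to the other, non-negative symbols give non-negative forms, and $L^p$ operator bounds hold for $(\E|\cdot|^p)^{1/p}$.
\item For a bounded vector field $v(x)$ that is $C^1$ in $x$ and $n$,
\begin{equation}\label{ibp}
2\,\E\,n\Re\xi\cdot v=-\E\,(\nu\dv v+h\,n\tr v),\qquad
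\tr v(x):=\nabla_y\cdot\frac{\delta v(x)}{\delta n(y)}\Big|_{y=x}.
\end{equation}
\end{enumerate}

\subsubsection{An approximate ground state}

Define the non-negative multipliers
\[
a=\omega-\frac{k^2}2,\qquad\chi=\frac\eta{\eta+2\omega},\qquad\beta=2\widehat U-\frac ar,\qquad w=\frac\beta{\eta+2\omega}.
\]
We have $\omega\ge c|k|$ and $a^2+k^2a=rk^2\widehat U$. It follows that $a\le r\widehat U$, $a\le C\omega\widehat U$, $a\chi\le\eta$, and
\begin{equation}\label{alg}
\begin{gathered}
rk^2w=a(1-\chi),\qquad rk^2w^2=(\widehat U-a/r)(1-\chi)^2,\\
\widehat U\chi\le U_\eta:=\widehat U-k^2w-rk^2w^2\le2\widehat U\chi .
\end{gathered}
\end{equation}
Let $K_s$ be the kernel of $e^{-s\omega}\kappa^4$, and let $P_s(x)=\pi^{-2}(1+s)\big((1+s)^2+x^2\big)^{-2}$ be the Poisson kernel. The next lemma is proved in the Appendix.

\begin{lem}\label{lem:ker}
Let $\varpi$ be a fixed polynomial in $k$.
\begin{enumerate}
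\item[(i)] For $s\le1$, $\|e^{-s\omega}\|_1+s^{1/2}\|\nabla e^{-s\omega}\|_1\le C$. For $s\ge1$ and $i\ge0$, $\|\nabla^ie^{-s\omega}\|_1\le C_is^{-i}$. Also $\|\varpi a\|_1\le C_\varpi$. The same bounds hold for each derivative in $r$.
\item[(ii)] $|\nabla^iK_s|+|\nabla^iP_s|\le C(1+s)^{-i}P_s$ for $s\ge0$ and $i\le20$.
\item[(iii)] $\|\varpi af\|_{L^1}\le C_\varpi\|f\|_{L^1}^{1/2}\|\Delta f\|_{L^1}^{1/2}$.
\end{enumerate}
\end{lem}

Writing powers of $(\eta+2\omega)^{-1}$ as Laplace transforms, and using \eqref{alg}, we deduce
\begin{equation}\label{L1}
\begin{gathered}
\|\chi\|_1+\|\varpi\nabla^2w\|_1+\|\varpi k^2w^2\|_1\le C_\varpi,\\
\|\nabla(\eta+2\omega)^{-1}\|_1+\|\varpi\nabla w\|_1+\|\varpi\nabla^2w^2\|_1\le C_\varpi\lambda .
\end{gathered}
\end{equation}

A \emph{polynomial field} of degree $m$ and \emph{order} $m+4l$ is an expression
\[
A[\nu](x)=h^l\int f(x-y_1,\dots,x-y_m)\,\nu(dy_1)\cdots\nu(dy_m).
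\]
Here $f$ may depend on $\rho$ and $r$, and each of its derivatives in $(y,r)$ is required to have $L^1(\R^{3m})$ norm $\lesssim1$. We use the same name for finite sums of such terms. Writing $\nu=\kappa^{-1}g$, we see that a field of order $j$ satisfies
\begin{equation}\label{size}
|A[\nu]|\lesssim\tau^j\qquad\text{if }|g|\le\tau\text{ and }h\le\tau^4 .
\end{equation}
A product containing a bare factor $\nu$ or $n$ is understood to be convolved with a fixed mollifier, which changes neither $\int_\Lambda$ nor $\E$. The class of kernels is preserved by tensor products, differentiation, integration over some variables, and restriction to subspaces. Hence polynomial fields are closed under products and under $\tr$, and $\tr$ lowers the order by one. So does passing to the functional derivative $A'$ of $\int A$.

We write $A\simeq\tilde A$ if the constant terms agree and $\int(A-\tilde A)[\nu]\,dx=0$ for all $\nu\in C_c^\infty$. In that case the integrals over any torus agree. So do the averages $\E$ if $\kappa\nu$ is bounded, because $\theta(t,x/L)$ can then be replaced by $\theta(t,y_1/L)$.

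Suppose a wave function has logarithmic gradient $-B[\nu](x_i)$ in $x_i$. Its local energy is then the integral of
\begin{equation}\label{V}
\cV(B)=\tfrac12n\,U*n-\tfrac h2U(0)n+\tfrac12\nu\dv B-\tfrac12n|B|^2+\tfrac h2n\tr B .
\end{equation}
We choose $B$ so that only very long waves contribute to the non-linear part of $\cV(B)$. From now on, $\nu_s=e^{-s\omega}\nu$.

\begin{lem}\label{lem:formal}
There are polynomial fields $A_j$, $3\le j\le5M$, of order $j$ and with all degrees at least two, such that the following holds. Let
\[
S=\tfrac12\nu\,w\nu+\sum_j\int_0^\infty e^{-\eta s}A_j[\nu_s]\,ds,\qquad B=\nabla S' .
\]
Then $B=B_1+\dots+B_{5M-1}$, where $B_1=\nabla w\nu$ and $B_j$ is a polynomial field of order $j$. Moreover
\begin{equation}\label{formal}
\cV(B)\simeq e_*+\mu_*\nu+\tfrac12\nu\,U_\eta\nu+\mathcal W+\mathcal Z,
\end{equation}
where $\mathcal Z$ consists of polynomial fields of order greater than $5M$, and
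\[
\mathcal W=\sum_j\int_0^\infty e^{-\eta s}\big(\eta A_j[\nu_s]+A_j'[\nu_s]\,a\chi\nu_s\big)\,ds .
\]
The numbers $e_*(r)$ and $\mu_*(r)$ are bounded by $C$, and
\begin{equation}\label{estar}
\|e_*-\tfrac12\widehat U(0)r^2-he_{\rm B}\|_{C^\gamma(I)}\lesssim h^2\qquad\text{for each }\gamma .
\end{equation}
\end{lem}

\begin{proof}
The contribution of $A_j$ to $B$ is
\[
B_{j-1}=\int_0^\infty e^{-\eta s}\,\nabla e^{-s\omega}A_j'[\nu_s]\,ds .
\]
By Lemma~\ref{lem:ker}(i), the kernel of the integrand has norms $\lesssim e^{-\eta s}(1+s)^{-1}$. Thus $B_{j-1}$ is a polynomial field of order $j-1$.

The part of order two in $\cV(B)$ is $\simeq\frac12\nu\,U_\eta\nu$. For $j\ge3$, the field $B_{j-1}$ first enters $\cV(B)$ at order $j$, through
\[
\tfrac12\nu\dv B_{j-1}-rB_1\cdot B_{j-1}\simeq-\int_0^\infty e^{-\eta s}A_j'[\nu_s]\,(\omega-a\chi)\nu_s\,ds .
\]
Since $A_j'[\nu_s]\,\omega\nu_s\simeq-\partial_sA_j[\nu_s]$, this equals $-A_j$ plus the $j$-th term of $\mathcal W$. All other terms of order $j$ in $\cV(B)$ involve only $B_1,\dots,B_{j-2}$. We define $A_j$ as the sum of those of degree at least two, and put those of degree zero and one into $e_*$ and $\mu_*$. This gives \eqref{formal}.

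The constant terms of first order in $h$ are $\frac h2r(\tr B_1-U(0))$. By \eqref{alg}, $r\tr B_1=\int a(1-\chi)\,dk/(2\pi)^3$. The contribution of $\chi$ is $O(\eta)$, with all its derivatives in $r$. This proves \eqref{estar}.
\end{proof}

\subsubsection{Saturation}

In a large system, $g$ is large somewhere. We measure this by
\[
\cL_\alpha=\E\,g^2\,1_{|g|\ge\alpha},\qquad\cL=\cL_{h^{1/4}} .
\]
Given $\tau\ge h^{1/4}$, let
\[
z=\max\{-\tau,\min\{g,\tau\}\},\qquad d=g-z,\qquad\zeta=\kappa^{-1}z,
\]
and write $z_s=e^{-s\omega}z$, $\zeta_s=e^{-s\omega}\zeta$. Clearly $\E(\tau|d|+d^2)\le\cL$. The sum of $\tau\E|d|$ over the values $\tau=2^ih^{1/4}$, $0\le i\le\log_2\log\rho$, is at most $2\cL$. We fix one of these values for which
\begin{equation}\label{pigeon}
\tau\,\E|d|\le\frac{2\cL}{\log_2\log\rho}.
\end{equation}
This choice may depend on the state, on $\theta$ and on $L$. In any case $\tau\lesssim h^{1/4}$.

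Fix $\vartheta\in C_c^\infty(\R^2)$ with $\vartheta(y,y')=y$ on a square $[-C_1,C_1]^2$, where $C_1$ is large depending on $U$ and $I$. For a polynomial field $A$ put
\begin{equation}\label{sat}
\sigma_s=\tau\,\vartheta\Big(\frac{K_s*\nu}\tau,\frac{P_s*\nu}\tau\Big),\qquad A^s=A[\kappa^{-4}\sigma_s].
\end{equation}
If $A$ has order $j$, then $A^s$ and its derivatives in $x$ are $\lesssim\tau^j$ for every configuration. If $|g|\le\tau$, then $A^s=A[\nu_s]$. The second argument of $\vartheta$ ensures that $\vartheta$ and its derivatives vanish unless $P_s*n\le C$.

One lemma controls all errors due to saturation. Call a field \emph{tame, of order $j$ and weight $\mathsf w$}, if it is a superposition of expressions
\[
\tau^{j-i}\,(\mu_1*g)\cdots(\mu_i*g)\;f\Big(\frac{\mu_{i+1}*g}\tau,\dots,\frac{\mu_{m}*g}\tau\Big),\qquad0\le i\le2,
\]
with coefficients of total variation at most $\mathsf w$. Here the $\mu_l$ are measures of total variation at most one, and $\|f\|_\infty+\sum_l\|\partial_lf\|_\infty\le1$.

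\begin{lem}\label{lem:tame}
For such a field $F$ one has $\big|\E F-\E F|_{g=z}\big|\le C\,\mathsf w\,\tau^{j-2}\cL$.
\end{lem}

\begin{proof}
Replace $g$ by $z$ first in the $i$ linear factors and then in $f$. Each replacement changes the expression by at most $C\tau^{j-2}\mu*(\tau|d|+d^2)$, for some probability measure $\mu$.
\end{proof}

We explain once how the lemma is applied. Taking the functional derivative of $A^s(x)$ at a point $y$ differentiates one factor $\vartheta$. This lowers the order by one and attaches a kernel $K_s$ or $P_s$ ending at $y$. All expressions below are formed by multiplying such derivatives, differentiating in the end points, identifying some of them, and integrating against at most two of the measures $n$, $\nu$. After writing $\nu=\kappa^{-1}g$ and moving $\kappa^{-1}$ onto the kernels, the result is tame. No kernel $K_s$ receives more than fifteen derivatives.

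The kernels form a connected graph. To bound the weight, estimate the factors $K_s$, $P_s$ that close a loop in $L^\infty$, and all other kernels in $L^1$. By Lemma~\ref{lem:ker}(ii), a derivative on $K_s$ or $P_s$ gains $(1+s)^{-1}$ in either norm. On the torus the factors closing a loop are periodized; the additional images disappear as $L\to\infty$ by dominated convergence. Finally, at $g=z$ all arguments of $\vartheta$ lie inside the square where it is linear. So $F|_{g=z}$ is the polynomial field given by the same computation without saturation, evaluated at $\zeta$.

\subsubsection{The energy estimate}

Let $b=B^0$ and $b_1=B_1^0$ be the saturated versions of $B$ and $B_1$, and let $q_i=\xi_i+b(x_i)$. Set
\[
\cQ=\E\,n|q|^2,\qquad\cR=\E\,z\chi z=\eta\int_0^\infty e^{-\eta s}\|z_s\|^2ds,\qquad\cX=\cQ+\cR+\cL .
\]
The three terms of $\cX$ measure excitations, very long waves, and large fields.

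\begin{lem}\label{lem:key}
Let $\varepsilon=\E\mathcal H-e_*-\mu_*\E\nu$. Then
\[
\tfrac12(\E\nu)^2+\E\,n|\Im\xi|^2\le\cX\le C(\varepsilon+C\eta).
\]
\end{lem}

\begin{proof}
The first inequality follows from $\Im\xi=\Im q$ and $\E\nu=\E z_s+\E d$. For the second we also need $\cD=\E\,d\,\widehat U\kappa^{-2}d\ge0$.

\emph{Step 1: completing the square.} By \eqref{ibp}, $\E\mathcal H=\frac12\cQ+\E\cV(b)$. The part of order two in $\cV(b)$ is
\[
\tfrac12\nu\,U*\nu+\tfrac12\nu\dv b_1-\tfrac r2|b_1|^2 .
\]
Write $\sigma_0=\kappa^3z+\tilde d$, so that $|\tilde d|\le C\tau$ and $\E|\tilde d|\le C\E|d|$. Insert $\nu=\zeta+\kappa^{-1}d$ and $b_1=\nabla w(\zeta+\kappa^{-4}\tilde d)$. By the first line of \eqref{L1}, the average of this part is
\[
\tfrac12\E\,\zeta U_\eta\zeta+\tfrac12\cD+O(\tau\E|d|).
\]
We have $\widehat U\ge c$ near $k=0$ and $\chi\le C\eta$ elsewhere, so \eqref{alg} gives $\E\,\zeta U_\eta\zeta\ge c\cR-C\eta$.

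The terms of higher order are tame with weight $\lesssim1$. Setting $g=z$ in them costs $\lesssim\tau\cL$, after which \eqref{formal} applies. In $\mathcal W[\zeta]$ we estimate two factors in the norm $\|\cdot\|$ and the others by $C\tau$. Since $a\chi\le\eta$, this gives
\begin{equation}\label{soft}
|\E\mathcal W[\zeta]|\lesssim\tau\eta\int_0^\infty e^{-\eta s}\|z_s\|^2ds=\tau\cR .
\end{equation}
By \eqref{size}, $|\mathcal Z[\zeta]|\le\eta$. The terms of degree one and higher order carry a factor $h$, so returning from $\zeta$ to $\nu$ in them costs at most $\tau\E|d|$. Together with \eqref{pigeon}, these bounds yield
\begin{equation}\label{step1}
c(\cQ+\cR+\cD)\le\varepsilon+C\eta+\frac{C\cL}{\log\log\rho}.
\end{equation}

\emph{Step 2: very large fields.} Let $\phi$ be a Schwartz probability density whose Fourier transform is supported in a small ball on which $\widehat U\ge c$. The kernels satisfy $\kappa\le C\phi*\kappa$, so
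\[
0\le r+g=\kappa n\le C(r+\tau+\phi*d).
\]
Hence there is a constant $C_0\ge1$ with
\begin{equation}\label{verylarge}
\|(|g|-C_0)_+\|^2\le C\|\phi*d\|^2\le C\cD .
\end{equation}

\emph{Step 3: moderately large fields.} Let $\alpha=2^{-i}h^{1/4}$ with $1\le i\le5M$. Choose a smooth odd function $G$ with $|G'|\le C$ and $0\le G(y)\le\min\{y,C_0\}$ for $y\ge0$. We require that $G$ vanishes on $[0,\alpha]$ and that $G(y)\ge\frac12\min\{y,C_0\}$ for $y\ge2\alpha$. Write $G$ for $G(g)$. Then
\begin{equation}\label{Gg}
\|G\|^2\le\E Gg\le\cL_\alpha,\qquad\cL_{2\alpha}\le C\,\E Gg+C\cD .
\end{equation}
We apply \eqref{ibp} to $v=\kappa v_0$, where $v_0=\nabla(\eta+2\omega)^{-1}G$:
\begin{equation}\label{test}
\E\big(rb_1\cdot v-\tfrac12\nu\dv v\big)=\E\,n\Re q\cdot v-\E\big(\nu b+r(b-b_1)\big)\cdot v+\tfrac h2\E\,n\tr v .
\end{equation}
By \eqref{alg}, the left side equals
\[
\tfrac12\E Gg-\E\,G\Big[\tfrac12\chi(z+d)+\frac a{\eta+2\omega}\big(d+\chi z-(1-\chi)\kappa^{-3}\tilde d\big)\Big].
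\]
Since $a/\omega\le C\widehat U$ and $\chi\le C(\widehat U+\eta)$, the squared norm of the bracket is at most $C(\cR+\cD+\tau\E|d|+\eta\cL)$.

We turn to the right side of \eqref{test}. The symbol $k/(\eta+2\omega)$ satisfies Mikhlin's condition uniformly in $\eta$. Hence $\|v_0\|^2+\E|v_0|^4\le C\|G\|^2$, because $G$ is bounded. Jensen's inequality and \eqref{verylarge} give
\[
\E\,n|v|^2\le\E(r+g)|v_0|^2\le C(\|G\|^2+\cD).
\]
So the first term is at most $C\cQ^{1/2}(\|G\|^2+\cD)^{1/2}$. By \eqref{leib} and \eqref{L1}, the second term is
\[
\lesssim\tau^2\E|G|+\tau\|d\|\,\|G\|\lesssim\tau\cL_\alpha .
\]
For the third, the periodized kernel of $\kappa\nabla(\eta+2\omega)^{-1}$ is bounded by $C\lambda$. Thus $|\tr v|\lesssim\kappa1_{|g|\ge\alpha}$, and the term is
\[
\lesssim h\,\E(r+g)1_{|g|\ge\alpha}\lesssim\tau^2\cL_\alpha .
\]
We absorb $\|G\|^2$ by \eqref{Gg} and arrive at
\[
\cL_{2\alpha}\le C(\cQ+\cR+\cD+\tau\E|d|)+h^{1/5}\cL_\alpha .
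\]
Iterate this $5M$ times, and use $\cL_\alpha\le\cL+1$ in the last step. With \eqref{pigeon} we obtain $\cL\le C(\cQ+\cR+\cD+\eta)$. Combining this with \eqref{step1} proves the lemma.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:eos} and Theorem~\ref{thm:euler}}\label{sec:main}

We need two more estimates, which are proved in Sections~\ref{sec:stress} and~\ref{sec:upper}.

\begin{lem}\label{lem:stress}
There are matrices $\Pi_0,\Pi_1$, independent of the states and of $\theta$, such that
\[
|\E\Pi-\Pi_0-\Pi_1\E\nu|\le C\lambda(\cX+\eta).
\]
\end{lem}

\begin{lem}\label{lem:upper}
For $r\in I$ one has $e_\rho(r)\le e_*(r)+C\eta^{1/2}$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:eos}]
Apply Lemma~\ref{lem:key} to ground states with $hN/L^3\to r'$, with $\theta$ independent of $x$. Since $\cX\ge0$,
\begin{equation}\label{lower}
e_\rho(r')\ge e_*(r)+\mu_*(r)(r'-r)-C\eta\qquad(r\in I,\ r'>0).
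\end{equation}
With Lemma~\ref{lem:upper} this gives $|e_\rho-e_*|\le C\eta^{1/2}$ on $I$.

The function $e_*=e_*^{(M)}$ is defined for all $r>0$. Choose $\rho_M\uparrow\infty$ such that, for $\rho\ge\rho_M$ and on $[1/M,M]$,
\[
|e_\rho-e_*^{(M)}|\le\rho^{-M/3},\qquad\|e_*^{(M)}-\tfrac12\widehat U(0)r^2\|_{C^M}\le1 .
\]
Set $\bar e_\rho=e_*^{(M)}$ for $\rho_M\le\rho<\rho_{M+1}$. The first claim follows. The difference $\bar e_\rho-e_*^{(8)}$ is $O(\rho^{-4})$ on $I$ and bounded in $C^{2\gamma}(I)$. It is therefore $O(\rho^{-2})$ in $C^\gamma(I)$, and the second claim follows from \eqref{estar}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:euler}]
\emph{Step 1: identification of the constants.} Taking $r'=r\pm\eta^{1/4}$ in \eqref{lower} shows that $|\mu_*-\bar e_\rho'(r)|\le C\eta^{1/4}$. Put
\[
\bar\varepsilon=\E\mathcal H-\bar e_\rho(r)-\bar e_\rho'(r)\E\nu .
\]
Then $|\varepsilon-\bar\varepsilon|\le C\eta^{1/2}+C\eta^{1/4}\cX^{1/2}$, and Lemma~\ref{lem:key} gives $\cX\le C(\bar\varepsilon+C\eta^{1/2})$.

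Consider the $N$-particle ground state on the torus with $hN/L^3=r'$. It is unique, hence invariant under the cubic group. Its mean stress is therefore a multiple $p^{(N)}(r')$ of the identity, and it is bounded uniformly in $N$. Rescaling to a fixed torus and using the Feynman--Hellmann formula, we get
\[
\frac d{dr'}\frac{E(N,L)}N=\frac{p^{(N)}(r')}{r'^2},\qquad\text{while}\qquad\frac d{dr'}\frac{\bar e_\rho(r')}{r'}=\frac{p_\rho(r')}{r'^2}.
\]
By Theorem~\ref{thm:eos}, the integrals of $(p^{(N)}-p_\rho)/r'^2$ over $[r-\eta^{1/4},r]$ and $[r,r+\eta^{1/4}]$ are thus $O(\eta)$ in the limit $N\to\infty$. On these intervals Lemma~\ref{lem:stress} gives
\[
\limsup_{N\to\infty}|p^{(N)}(r')-\Pi_0-\Pi_1(r'-r)|\le C\lambda\eta^{1/2}.
\]
Fatou's lemma and Taylor's formula now imply
\[
|\Pi_0-p_\rho(r)|+\eta^{1/4}|\Pi_1-p_\rho'(r)|\le C\lambda\eta^{1/2}.
\]
Let $\delta=\eta^{1/3}$. For arbitrary sequences of states we conclude that
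\begin{equation}\label{closure}
\begin{gathered}
|\E\Pi-p_\rho(r)-p_\rho'(r)\E\nu|\le C\log(1/\delta)\,(\bar\varepsilon+\delta),\\
(\E\nu)^2+\E\,n|\Im\xi|^2\le C(\bar\varepsilon+\delta).
\end{gathered}
\end{equation}

\emph{Step 2: the limit $L\to\infty$.} The bounds on $N$ and $\mathcal E_L$ imply $\langle H\rangle=O(L^3)$, by Schwarz's inequality. It suffices to prove the claim along a subsequence of any given sequence of $L$'s. We may thus assume that the rescaled expectations of $n$, $n\Im\xi$, $\mathcal H$, $\Pi$ converge weakly on $[0,T]\times\T$. Denote the limits by $\mathsf n,\mathsf J,\mathsf H,\mathsf P$. Each is of the form $dt$ times a bounded family of measures on $\T$.

The Schr\"odinger equation gives
\[
\partial_t\mathsf n+\dv\mathsf J=0,\qquad\partial_t\mathsf J+\dv\mathsf P=0,\qquad\mathsf H_t(\T)=\text{const}.
\]
For the second equation, test the momentum balance with $\phi(x/L)$, symmetrize the pair forces, and expand $\phi(x_i/L)-\phi(x_{i'}/L)$ to first order. The remainder and the term with $\Delta\dv\phi$ are $O(L^{-1})$ after rescaling. These identities also give equicontinuity. So $n_t^L$ and $J_t^L$ converge weakly, uniformly in $t$.

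Define the measures
\begin{align*}
\mathsf X&=\mathsf H-u\cdot\mathsf J+\big(\tfrac12|u|^2-\bar e_\rho'(r)\big)\mathsf n+p_\rho(r),\\
\mathsf Y&=\mathsf P-u\otimes\mathsf J-\mathsf J\otimes u+\mathsf n\,u\otimes u-p_\rho(r)-p_\rho'(r)(\mathsf n-r).
\end{align*}
First let $r$ and $u$ be constants. Apply a Galilei transformation to $\Psi_t$, with velocities in $(2\pi/L)\mathbb Z^3$ that converge to $u$, and use \eqref{closure}. Since $\theta$ is arbitrary, we obtain inequalities between measures, valid for every $\epsilon>0$:
\begin{equation}\label{meas}
\begin{gathered}
|\mathsf Y|\le C\log(1/\delta)(\mathsf X+\delta),\\
|\mathsf n-r|+|\mathsf J-\mathsf nu|\le\epsilon(1+\mathsf n)+C\epsilon^{-1}(\mathsf X+\delta).
\end{gathered}
\end{equation}
The coefficients are continuous in $(r,u)$. By using fine partitions, \eqref{meas} extends to the functions $r_t(x)$, $u_t(x)$ of Condition~\ref{cond}.

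\emph{Step 3: Gr\"onwall's argument.} Let $\mathcal E(t)=\mathsf X_t(\T)$, so that $\mathcal E(0)=\lim\mathcal E_L$. By \eqref{euler},
\[
\partial_tu=-u\cdot\nabla u-\nabla\bar e_\rho'(r),\qquad(\partial_t+u\cdot\nabla)\bar e_\rho'(r)=-p_\rho'(r)\dv u,
\]
and $\frac d{dt}\int p_\rho(r)=\int(p_\rho-rp_\rho')\dv u$. Together with the conservation laws this gives $\mathcal E'=-\int\nabla u:d\mathsf Y_t$. Hence
\[
\mathcal E'(t)\le C_*\|\nabla u_t\|_\infty\log(1/\delta)\,(\mathcal E(t)+\delta).
\]
Taking $M=12i$, we can use this with $\delta=\rho^{-4i}$ for any $i\in\mathbb N$, and $C_*$ does not depend on $i$.

Divide $[0,T]$ into at most $l=\lceil2C_*\Gamma\rceil+1$ intervals on which $C_*\int\|\nabla u_t\|_\infty dt\le\frac12$. If $\mathcal E\le\rho^{-4i}$ at the start of such an interval, then $\mathcal E\le2\rho^{-2i}\le\rho^{-i}$ throughout it. With $\gamma'=4^{l+1}\gamma$ we obtain $\mathcal E\le\rho^{-4\gamma}$ on $[0,T]$. Only finitely many values of $M$ have been used.

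Finally, apply the second line of \eqref{meas} with $\delta=\rho^{-4\gamma}$ and $\epsilon=\rho^{-2\gamma}$. It bounds the total variations of $\mathsf n_t-r_t$ and $\mathsf J_t-r_tu_t$ by $C(1+\Gamma)\rho^{-2\gamma}$ for almost every $t$. By weak continuity this holds for all $t$.
\end{proof}

\subsection{The averaged stress}\label{sec:stress}

Here we use the average over time. It allows us to trade any polynomial field of degree at least two for fields of higher order.

\begin{lem}\label{lem:virial}
Let $A$ be a polynomial field of order $j$ and degree at least two. There is a finite sum $A^+$ of polynomial fields of order greater than $j$, independent of the states and of $\theta$, such that
\[
|\E A[\zeta]-\E A^+[\zeta]|\lesssim\tau^{j-2}\cX .
\]
For $j=2$ the right side can be replaced by $C\lambda\cX$ in each of the following cases:
\begin{enumerate}
\item[(a)] each derivative of the kernel of $A$ is bounded in $L^1$ independently of $\rho$ and $M$;
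\item[(b)] $A=(\mathbf e\cdot B_1)^2$ for a unit vector $\mathbf e$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: the virial identity.} Set
\[
\Phi(x)=\int_0^\infty s\,e^{-\eta s}A^s(x)\,ds .
\]
For fixed $x$ this is a $C^4$ function of $X$, bounded uniformly in $L$. Let $\mathsf K=\nabla_X^2\Phi$. The Schr\"odinger equation gives
\[
\partial_t^2\langle\Phi\rangle=\big\langle\bar\xi\cdot\mathsf K\xi-\nabla_XV\cdot\nabla_X\Phi-\tfrac14\Delta_X^2\Phi\big\rangle,
\]
where $\langle\cdot\rangle$ is the integral against $|\Psi_t|^2$. After averaging with $\theta$, the left side is $O(L^{-2})$. Substitute $\xi=q-\mathbf b$, where $\mathbf b=(b(x_i))_i$, and integrate by parts in $X$. This yields
\begin{equation}\label{vir}
\E\,\bar q\cdot\mathsf Kq+\E\cM\Phi=0,
\end{equation}
where
\[
\cM\Phi=\dv_X(\mathsf K\mathbf b)-\mathbf b\cdot\mathsf K\mathbf b-\nabla_XV\cdot\nabla_X\Phi-\tfrac14\Delta_X^2\Phi .
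\]

\emph{Step 2: the Hessian.} Let $\partial$ be the derivative in $X$ along the real or the imaginary part of the vector $q$, which is held fixed. Derivatives of $\sigma_s$ vanish unless $P_s*n\le C$, and in that case $(P_s*n|q|)^2\le CP_s*n|q|^2$. Lemma~\ref{lem:ker}(ii) therefore gives
\[
|\partial\sigma_s|^2+\tau|\partial^2\sigma_s|\le C(1+s)^{-2}\,P_s*n|q|^2 .
\]
We also have
\begin{equation}\label{onelog}
\int_0^\infty s\,e^{-\eta s}(1+s)^{-2}ds\le C\lambda .
\end{equation}
Hence $|\E\,\bar q\cdot\mathsf Kq|\lesssim\tau^{j-2}\cQ$. In case (a) the bound is $C\lambda\cQ$.

\emph{Step 3: computation of $\cM\Phi$.} Let $\Phi_l(y_1,\dots,y_l)$ be the $l$-th functional derivative of $\Phi$ in $n$. We also regard it as a multilinear form. Then
\[
\mathsf K_{ii'}=h\,\delta_{ii'}\nabla^2\Phi_1(x_i)+h^2\,\nabla\nabla'\Phi_2(x_i,x_{i'}),\qquad\Delta_X=D_1+hD_2,
\]
where $D_1\Phi=\int n\,\Delta\Phi_1$ and $D_2\Phi=\int n(dy)\,(\nabla\cdot\nabla'\Phi_2)(y,y)$. Put
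\[
Y=-\tfrac12\Delta\nu-r\dv b_1,\qquad\tilde Y=-\dv\big(\nu b+r(b-b_1)\big),\qquad\dot b(y,y')=\nabla_{y'}\frac{\delta b(y)}{\delta n(y')}.
\]
We use $\dv_X(\mathsf K\mathbf b)=\mathbf b\cdot\nabla_X\Delta_X\Phi+\mathsf K:\nabla_X\mathbf b$ and drop the integrals of total derivatives against the constant $r$. The result is $\cM=\cM_0+\cM_1$, with
\begin{align*}
\cM_0\Phi={}&-\Phi_2(Y,Y)-\Phi_1(\omega^2\nu),\\
\cM_1\Phi={}&-\Phi_2(2Y+\tilde Y,\tilde Y)+\int\nu\dv(\nabla^2\Phi_1\,b)-\int n\,b\cdot\nabla^2\Phi_1\,b\\
&+\frac12\iint\nu(dy)\nu(dy')\,W(y-y'):\int_0^1\nabla^2\Phi_1\big(y'+t(y-y')\big)\,dt\\
&+h\,\mathbf b\cdot\nabla_XD_2\Phi+h\sum_{i,i'}\mathsf K_{ii'}:\dot b(x_i,x_{i'})-\frac h4\big(D_1D_2+D_2D_1+hD_2^2\big)\Phi .
\end{align*}
The term with $W$ is $-\int\nu\,\nabla\Phi_1\cdot\nabla U*\nu$, symmetrized. In this form, every term of $\cM_1\Phi$ has at least two spatial derivatives on $\Phi_l$ and at most two factors $n$ or $\nu$. By \eqref{onelog} it is tame with weight $\lesssim1$.

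All these terms have order greater than $j$. Indeed, $\Phi_l$ has order $j-l$, the fields $\nu,b,Y$ have order at least one, and $\tilde Y$ has order at least two. In the last line, $\Phi_l$ comes with a factor $h$ if $l\le3$ and with $h^2$ if $l=4$.

Let $A^+$ be $\cM_1\Phi$ computed without saturation, that is, with $A[\nu_s]$ and $B$ in place of $A^s$ and $b$. It is a sum of polynomial fields, by Lemma~\ref{lem:ker}(i) and \eqref{onelog}. Lemma~\ref{lem:tame} gives
\[
|\E\cM_1\Phi-\E A^+[\zeta]|\lesssim\tau^{j-1}\cL .
\]

\emph{Step 4: the leading term.} We have $Y=-\frac12\Delta\kappa^{-1}g+a(1-\chi)\kappa^{-4}\sigma_0$. By Lemma~\ref{lem:ker}(ii) and (iii), $K_s*Y$ and $P_s*Y$ have the form $\mu*g+\mu'*\sigma_0$, with measures of total variation at most $C(1+s)^{-1}$. Likewise, $K_s*\omega^2\nu$ and $P_s*\omega^2\nu$ have the form $\mu*g$, with total variation at most $C(1+s)^{-2}$. Thus $\cM_0\Phi$ is tame of order $j$. Its weight is $\lesssim1$, and at most $C\lambda$ in case (a). We use Lemma~\ref{lem:tame} to set $g=z$.

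At $g=z$ one has $Y=(\omega-a\chi)\zeta$, and therefore
\[
\cM_0A^s\big|_{g=z}=-\partial_s^2A[\zeta_s]+A^{(2)}[\zeta_s]\big((2\omega-a\chi)\zeta_s,\,a\chi\zeta_s\big),
\]
where $A^{(2)}$ is the second functional derivative of $A(x)$. For the first term,
\[
\int_0^\infty s\,e^{-\eta s}\partial_s^2A[\zeta_s]\,ds=A[\zeta]+\int_0^\infty(\eta^2s-2\eta)e^{-\eta s}A[\zeta_s]\,ds .
\]
For the second, $s\|\omega z_s\|\le C\|z_{s/2}\|$ and $\|a\chi z_s\|\le\eta\|z_{s/2}\|$. As in \eqref{soft}, we obtain
\[
\big|\E\cM_0\Phi|_{g=z}+\E A[\zeta]\big|\lesssim\tau^{j-2}\,\eta\int_0^\infty(1+\eta s)e^{-\eta s}\|z_{s/2}\|^2ds\le C\tau^{j-2}\cR .
\]
In case (a) the implied factor is a constant. Inserting these bounds in \eqref{vir} proves all claims except (b).

\emph{Step 5: case (b).} The kernel of $B_1$ has norm of order $\lambda$, so we use a different $\Phi$. Put $\tilde A=\frac16(\beta\nu)^2$, which satisfies (a). Define $\Phi$ from $\tilde A$, with $K_s$ in \eqref{sat} replaced by $s\,\mathbf e\cdot\nabla K_s$; the field $b$ is unchanged. The new kernel obeys Lemma~\ref{lem:ker}(ii) for $i\le19$. So Steps 1--3 and the first paragraph of Step 4 apply as they stand.

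Without saturation, $\Phi\simeq\nu\,(\mathbf e\cdot k)^2\beta^2(\eta+2\omega)^{-4}\nu$. Hence
\[
\E\cM_0\Phi|_{g=z}=-\E\,\zeta\,(\mathbf e\cdot k)^2w^2\,\frac{2(\omega-a\chi)^2+2\omega^2}{(\eta+2\omega)^2}\,\zeta .
\]
The fraction is $1+O(\chi)$, and $k^2w^2\kappa^{-2}\le C$. The right side is therefore $-\E A[\zeta]+O(\cR)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stress}]
Since $\Pi$ is symmetric, it suffices to treat $\mathbf e\cdot\Pi\mathbf e$ for unit vectors $\mathbf e$. Let $v=\mathbf e\,(\mathbf e\cdot b)$. By \eqref{ibp},
\[
\E\,\mathbf e\cdot\Pi\mathbf e=\E\,n|\mathbf e\cdot q|^2+\E\Big(\tfrac12n\,(\mathbf e\cdot W\mathbf e)*n+\nu\dv v-n|v|^2+h\,n\tr v\Big).
\]
The first term is at most $\cQ$. In the second, the parts of order zero and one are affine in $\E\nu$. The part of order two is the saturated version of
\[
\nu\big(\tfrac12\mathbf e\cdot\widehat W\mathbf e-(\mathbf e\cdot k)^2w\big)\nu-r(\mathbf e\cdot B_1)^2 .
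\]
Write $\E(\mathbf e\cdot b_1)^2=\E\,\sigma_0(\mathbf e\cdot k)^2w^2\kappa^{-8}\sigma_0$. Then \eqref{L1} and Lemma~\ref{lem:tame} show that setting $g=z$ in the part of order two costs at most $C\lambda\cL$. In the parts of higher order it costs $\lesssim\tau\cL$.

The two terms of order two fall under cases (a) and (b) of Lemma~\ref{lem:virial}. We remove them at a cost $C\lambda\cX$. Next we remove the terms of degree at least two and of order $3,4,\dots,5M$, in this succession, at a total cost $\lesssim\tau\cX$. Terms of order greater than $5M$ are bounded by $\eta$. What remains is affine in $\E z$, with a slope $\lesssim h$. Replacing $\E z$ by $\E\nu$ costs at most $\cL$.
\end{proof}

\subsection{An upper bound on the ground-state energy}\label{sec:upper}

\begin{proof}[Proof of Lemma~\ref{lem:upper}]
We build a trial state on a torus $\Lambda_\ell$ of side $\ell\in[\ell_0,2\ell_0]$, where $\ell_0=\eta^{-1/2}$, with $N=\lceil\rho r\ell^3\rceil$ particles. Now $\tau=h^{1/4}$, and there is no saturation. The mean $\bar g$ of $g$ lies in $[0,h\ell^{-3}]$. Let $\mathsf S=\rho\int_{\Lambda_\ell}S[\nu]$, so that $\nabla_{x_i}\mathsf S=B(x_i)$. For a real Lipschitz function $F$ and $\Psi=Fe^{-\mathsf S}$,
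\begin{equation}\label{trial}
h\langle\Psi,H\Psi\rangle=\frac h2\int|\nabla_XF|^2e^{-2\mathsf S}dX+\int\Psi^2\Big(\int_{\Lambda_\ell}\cV_{\rm per}\Big)dX .
\end{equation}
Here $\cV_{\rm per}$ is \eqref{V} with $\tr B$ replaced by $\sum_{y\in\ell\mathbb Z^3}\tr_yB$, where $\tr_y$ is defined as in \eqref{ibp} but evaluated at the point $x+y$.

\emph{Step 1: the local energy.} Suppose $|g|\le\tau$. By Sobolev's inequality, $|\tr_yB|\le\psi_Q$ for $y$ in a unit lattice cube $Q$, with constants that satisfy $\sum_Q\psi_Q\lesssim1$.

For each $Q$, the set of $\ell\in[\ell_0,2\ell_0]$ for which $Q$ meets $\ell\mathbb Z^3\setminus\{0\}$ has measure at most $C$. Indeed, if this set is not empty, one side of $Q$ is $\pm[R,R+1]$ with $R\ge\ell_0-1$. The measure is then at most $\sum1/i$, summed over $R/2\ell_0\le i\le(R+1)/\ell_0$. By averaging, we can fix $\ell$ so that the terms with $y\ne0$ add up to $\lesssim\ell_0^{-1}$.

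We now use \eqref{formal} and estimate $\mathcal W$ as in \eqref{soft}. Since $\chi\le C\eta\ell$ on the non-zero modes,
\begin{equation}\label{loc}
\ell^{-3}\int\cV_{\rm per}\le e_*+C\ell^{-3}\int g\chi g+C\eta^{1/2}\le e_*+C\eta^{1/2}\qquad\text{if }|g|\le\tau .
\end{equation}

\emph{Step 2: a cutoff.} Let $p$ be a large even integer, depending on $M$. Let $\|\cdot\|_p$ refer to the normalized measure on $\Lambda_\ell$, and set
\[
\hat g_s=h^{-1/3}e^{-s\omega}(g-\bar g),\qquad y=\|\hat g_0\|_p,\qquad\cN=\int_0^\infty\|\hat g_s\|_p^p\,ds .
\]
We have $\|\hat g_s\|_p\le Ce^{-cs/\ell}y$. For $s\le\ell$ this follows from Lemma~\ref{lem:ker}(i), and for $s\ge\ell$ from summing the Fourier series of the kernel. Thus $\cN\le C_p\ell y^p$.

For independent uniformly distributed particles, Rosenthal's inequality bounds the mean of $y^p$ by $C_ph^{p/6}$. So the open set $\{\cN<1\}$ is not empty if $p$ is large.

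On this set $|g|\le\tau$. To see this, note that $e^{-s\omega}g(x)$ is Lipschitz in $(s,x)$ with constant $C\ell^3$. If $|g|>\tau$ somewhere, then $|\hat g_s(x)|\ge h^{-1/12}/2$ on a set of $(s,x)$ of measure $c(\tau\ell^{-3})^4$. For large $p$ this forces $\cN>1$.

\emph{Step 3: the cost of the cutoff.} Let $\mathcal G=\frac12\Delta_X-\nabla_X\mathsf S\cdot\nabla_X$. Then
\[
\mathcal Gg=-\omega g+a\chi g+\dv\kappa\big(\nu B+r(B-B_1)\big).
\]
On $\{\cN<1\}$, the field under the divergence is $\lesssim\tau^2$ by \eqref{leib} and \eqref{size}. Also $|a\chi g|\lesssim\eta\tau$, because $\|a(\eta+2\omega)^{-1}\|_1\lesssim1$ by Lemma~\ref{lem:ker}. Moreover, the periodized kernel of $\nabla e^{-s\omega}\kappa$ is bounded and $\kappa n\le C$, so
\[
|\nabla_X(e^{-s\omega}g)|^2\le Ch\,\|\nabla e^{-s\omega}\|_1 .
\]
In $\mathcal G\cN$, the term $-\omega g$ produces $\int_0^\infty\partial_s\|\hat g_s\|_p^p\,ds=-y^p$. For the other terms we use H\"older's inequality, $\eta\ell\le\tau$, and $\int_0^\infty e^{-cs/\ell}\|\nabla e^{-s\omega}\|_1ds\lesssim1$. This gives
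\[
\mathcal G\cN+y^p\lesssim h^{1/6}y^{p-1}+h^{1/3}y^{p-2}.
\]
For large $p$, Young's inequality and $\cN\le C_p\ell y^p$ yield
\[
\mathcal G\cN\le h^{p/7}-\tfrac12y^p\le h^{p/7}(1-\cN)\qquad\text{on }\{\cN<1\}.
\]
We choose $F=(1-\cN)_+$. Integration by parts gives
\[
\frac12\int|\nabla_XF|^2e^{-2\mathsf S}=\int F\,(\mathcal G\cN)\,e^{-2\mathsf S}\le h^{p/7}\int F^2e^{-2\mathsf S}.
\]
With \eqref{trial} and \eqref{loc} we obtain $hE(N,\ell)\ell^{-3}\le e_*+C\eta^{1/2}$.

\emph{Step 4: the thermodynamic limit.} This step is standard \cite{Rob,YY}. Take a function $\phi$ supported in a cube of side $\ell+2$, with $\sum_{y\in\ell\mathbb Z^3}\phi(x+y)^2=1$ and $\int|\nabla\phi|^2\le C\ell^2$. Multiply the periodic ground state, which is translation invariant, by $\prod_i\phi(x_i)$. Since $U\ge0$, this gives a normalized Dirichlet state of energy at most $E(N,\ell)+CN/\ell$. Copies of it, separated by the range of $U$, show that $e_\rho(r')\le e_*(r)+C\eta^{1/2}$ for some $r'=r+O(1/\ell)$. The function $e_\rho$ is convex and uniformly bounded near $I$, hence uniformly Lipschitz there. The lemma follows.
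\end{proof}

\subsection{Proof of Theorem~\ref{thm:sound}}\label{sec:sound}

\begin{proof}
By Theorem~\ref{thm:eos}, \eqref{euler} is a symmetrizable hyperbolic system near $(r,u)=(1,0)$, and each derivative of its coefficients is bounded uniformly in $\rho$. The standard energy estimates \cite{Maj} give a smooth solution on $[0,c/\alpha]$ with $\|(r_t-1,u_t)\|_{H^4}\le C\alpha$. So Condition~\ref{cond} holds with $I$ and $\Gamma$ independent of $\alpha$ and $\rho$.

The pair $(r-1,u)$ solves the linear system $\partial_tr+\dv u=0$, $\partial_tu+v_{\rm s}^2\nabla r=0$ up to a source of size $C\alpha^2$ in $H^3$. By Duhamel's formula,
\[
\big\|r_t-1-\alpha\cos\big(v_{\rm s}t\sqrt{-\Delta}\big)f\big\|_\infty\le C\alpha^2t .
\]
Theorem~\ref{thm:euler} now gives the first claim. Formula \eqref{speed} follows from Theorem~\ref{thm:eos} and $\partial_r^2\omega=-k^4\widehat U^2/4\omega^3$.
\end{proof}

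\section{Appendix}

\paragraph{The rules for $\E$.} The function $\theta^{1/p}$ is uniformly continuous. So its rescaling $\theta^{1/p}(t,\cdot/L)$ commutes with convolution by a finite measure, up to an operator whose norm on $L^p(\Lambda)$ tends to zero. For $p=1$ the same holds on measures.

All fields to which the rules are applied have bounded expectation per unit volume in the relevant norm. Rules 1 and 2 therefore reduce to Fubini's and Plancherel's theorems on $\Lambda$, and to the fact that periodization does not increase the $L^p$ norm of a convolution operator. The errors are controlled by the norms of the kernels, so the rules may be used under integrals over $s$ by dominated convergence.

For Rule 3, use $2|\Psi|^2\Re\xi_i=\nabla_{x_i}|\Psi|^2$ and $\dv_{x_i}[v(x_i)]=(\dv v+h\tr v)(x_i)$. The term with $\nabla\theta$ and the term $r\,\E\dv v$ are both $O(1/L)$.

\begin{proof}[Proof of Lemma~\ref{lem:ker}]
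Suppose a symbol satisfies $|\nabla^im(k)|\le C_i|k|^{1-i}$ for $|k|\le1$ and all $i$, and decays rapidly with all derivatives for $|k|\ge1$. A dyadic decomposition shows that its kernel is $O((1+|x|)^{-4})$.

The function $\omega/|k|=(r\widehat U+k^2/4)^{1/2}$ is smooth and bounded below, and its derivatives of positive order are bounded. Together with $a=rk^2\widehat U/(\omega+k^2/2)$, this shows that $\varpi a=|k|m_1+k^2m_2$ with Schwartz functions $m_1,m_2$. So the kernel of $\varpi a$ is $O((1+|x|)^{-4})$. Claim (iii) follows from this decomposition, the formula $|k|=c\int_0^\infty(1-e^{-tk^2})t^{-3/2}dt$, and
\[
\|(1-e^{t\Delta})f\|_{L^1}\le\min\{2\|f\|_{L^1},\,t\|\Delta f\|_{L^1}\}.
\]

For $s\le1$, write $e^{-s\omega}=e^{s\Delta/2}e^{-sa}$ and expand the second factor. Kernels that are $O((1+|x|)^{-4})$ form a Banach algebra under convolution. The derivatives of the kernel of $\kappa^4$ up to order twenty are bounded and decay exponentially. This gives (i) and (ii) for $s\le1$.

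For $s\ge1$, the rescaled symbol $e^{-s\omega(k/s)}-e^{-k^2}$ satisfies the hypothesis of the first paragraph uniformly in $s$. So do its products with monomials in $k$. Hence the kernel of $\nabla^ie^{-s\omega}$ is bounded by $C_is^{-i}P_s$, which gives (i) and (ii) for $s\ge1$. Derivatives in $r$ obey the same symbol estimates.
\end{proof}

\paragraph{Existence of local ground states.} Fill $\Lambda$ with cubes of side about $L^{1/2}$, separated by corridors as wide as the range of $U$. In a cube $Q$ centered at $Lx$, take the Dirichlet ground state of $\lfloor\rho r_0(x)|Q|\rfloor$ particles and multiply it by $\exp(iu_0(x)\cdot\sum_ix_i)$. Different cubes do not interact, and the corridors occupy a vanishing fraction of the volume. The Dirichlet energies per volume converge locally uniformly in the density. The symmetrized product of these states therefore has the required density, current and energy.

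\end{document}
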